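\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Syl}{\mathrm{Syl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Finite groups of local characteristic $p$ for large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For primes $p$ that are large compared with the sectional $p$-rank, a finite group of local characteristic $p$ with Sylow $p$-subgroups of class at least $6$ is shown to be almost simple of Lie type in characteristic $p$, unless it has a non-trivial normal $p$-subgroup or a strongly $p$-embedded $p$-local subgroup. The classification of the finite simple groups is not used, and no composition factor is assumed to be known.
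\end{abstract}

\maketitle

\section{Introduction}

This paper identifies the groups of Lie type among the finite groups of local characteristic $p$, for large $p$, without the classification of the finite simple groups. A group $N$ has \emph{characteristic $p$} if $C_N(O_p(N))\le O_p(N)$, and $G$ has \emph{local characteristic $p$} if all its $p$-local subgroups have characteristic $p$. The precise result is as follows (see Theorem~\ref{main}). \emph{For every $r$ there is a number $p_0(r)$ such that, if $p\ge p_0(r)$ and $G$ is a finite group of local characteristic $p$ whose Sylow $p$-subgroups have sectional rank at most $r$ and class at least $6$, then either $F^*(G)$ is a simple group of Lie type in characteristic $p$, or $O_p(G)\ne1$, or $G$ has a strongly $p$-embedded $p$-local subgroup.}

A theorem of this shape is the aim of the programme of Meierfrankenfeld, Stellmacher and Stroth \cite{MSS}. In that programme, and in the work on its final steps \cite{PPSS,PR,SS}, the composition factors of $p$-local or $2$-local subgroups are assumed to be known simple groups. Given the classification, our theorem can be checked by inspection. What is new is that it needs neither the classification nor any such assumption.

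The starting point was the article of Parker and Stroth \cite{PS}, which shows that $p$-local arguments cannot be enough. There a group $p^2{:}\SL_2(p)$ is attached to a parabolic-like group along a subgroup $W$ of order $p^2$ that is far from normal in the Sylow subgroup, and the result is a saturated fusion system. The systems of Clelland and Parker \cite{CP} are built in a similar way, and they occur with bounded sectional rank for all large $p$. Subgroups like $W$ are called pearls \cite{Gr}, and systems containing them are studied further in \cite{GPSB}. In these papers it is the list of simple groups that shows the systems to be exotic. We have to remove them by other means.

The proof has three stages. First we use the $p$-adic geometry of covers of the projective line to show that certain strongly closed subgroups are Sylow subgroups of their normal closures (Theorem~\ref{closed}). For $p=2$ this follows from Goldschmidt's theorem \cite{Go}, and for odd $p$ it follows, using the classification, from \cite{FF}. Our key inequality is modelled on the vanishing cycle formula of Raynaud and Wewers \cite{Ra,We}. Next we apply this result in the centralizer of an involution to eliminate pearls. In particular, for every $p\ge7$, no group of local characteristic $p$ has the fusion system of \cite{PS} (Proposition~\ref{ps}). Finally we construct a subgroup of Lie type by the method of Niles \cite{Ni}, and identify $G$ by a second application of Theorem~\ref{closed}.

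The substantial group theoretic results that we quote are those of Larsen and Pink \cite{LP}, Bundy, Hebbinghaus and Stellmacher \cite{BHS}, Delgado and Stellmacher \cite{DS}, Tits \cite{Ti}, Seitz \cite{Se} and Aschbacher \cite{As}. Each is stated where it is needed, and none depends on the classification. Properties of the groups of Lie type themselves can be found in \cite{GLS}.

\section{The covers}

In this section $p$ is any prime and $X$ is a finite group. We assume that $R\in\Syl_p(X)$ has exponent $p$ and that $R=A\times R_0$, where $A$ is abelian and strongly closed in $R$ with respect to $X$. Let $\cA$ be the set of elements of $X$ that are conjugate into $A$. For any $p$-subgroup $P$ of $X$, the set $P\cap\cA$ is a subgroup normalized by $N_X(P)$. We write $g_p$ for the $p$-part of an element $g$.

Let $k$ be a complete algebraically closed extension of $\mathbb Q_p$ with $|k^\times|=\mathbb R_{>0}$, and let $\cU$ be the Berkovich curve $\mathbb P^1_k\setminus\{0,1,\infty\}$, with coordinate $z$. Its skeleton $\Sigma$ consists of three rays running from the Gauss point $\xi_0$ to the punctures, and the components of $\cU\setminus\Sigma$ are open discs. A point $\xi$ of type $2$ has a radius $r(\xi)$, and $\log r$ measures length along segments. Fix a finite \'etale Galois cover $Y\to\cU$ whose group is a subgroup of $X$.

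Let $y\in Y$ lie over a point $\xi$ of type $2$, and let $D$ be the stabilizer of $y$. After a large extension of $k$, choose a rational point $\tilde\tau$ above $y$, and let $\tau$ be its image. For $s>0$ consider the preimage of the closed disc with centre $\tau$ and radius $r(\xi)e^{-s}$, and let $D^s$ be the stabilizer of its component through $\tilde\tau$. We say that this disc has \emph{relative radius} $e^{-s}$. Up to indexing, the $D^s$ are the upper ramification groups at $y$ (see \cite{Te}). They are normal in $D$ and lie in the wild inertia group, so they are $p$-groups. They decrease as $s$ increases, and $\xi$ determines them up to conjugacy. Let $P$ be the largest of them, and set
$$\delta(\xi)=\max\{s\mid D^s\ne1\},\qquad \eps(\xi)=\max\{s\mid D^s\not\subseteq\cA\},\qquad \delta_0=\frac{p}{p-1}\log|p|^{-1},$$
where the maximum of the empty set is $0$. Thus $\eps\le\delta$.

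The map $Y/D\to\cU$ is an isomorphism near the image of $y$. So a $kD$-module $V$ defines a connection on a neighbourhood of $\xi$. If $R_1,\dots,R_{\dim V}$ are its radii of convergence at a point $\xi'$, we call the numbers $\max(0,\log(r(\xi')/R_i))$ the \emph{depths} of $V$ at $\xi'$. The horizontal sections over a disc are the vectors fixed by the monodromy group of that disc. Hence the number of depths that are at least $s$ is the codimension in $V$ of the fixed space of the group $D^s$ belonging to $\xi'$. In particular, $\delta$ is the largest depth of the regular module.

For a function $f$ and a direction $v$ at $\xi$, let $\sigma_v(f)$ be the rate at which $f$ \emph{decreases} along $v$. We use three standard properties of radii of convergence (see \cite[Theorem 11.3.2]{Ke} and the main theorem of \cite{Pu}). In our notation they read as follows.
\begin{enumerate}
\item[(R1)] The depths are continuous and piecewise affine along segments.
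\item[(R2)] Suppose that a cover is \'etale over an open disc, and let $\xi_\rho$ be the point of radius $\rho$ on a ray in that disc. Then $\delta(\xi_{\rho'})\le\max(0,\delta(\xi_\rho)-\log(\rho/\rho'))$ for $\rho'<\rho$.
\item[(R3)] If all depths of $V$ are positive at $\xi$, and $m_V$ denotes their mean, then $\sum_v(\sigma_v(m_V)-1)=-2$. The sum is over all directions at $\xi$, and almost all its terms vanish.
\end{enumerate}
Here (R2) is Dwork's transfer theorem, and (R3) says that $\sum_i\log R_i$ is harmonic at $\xi$.

\begin{lemma}\label{depth}
The following hold.
\begin{enumerate}
\item Along segments, $\eps$ is continuous, and it is piecewise affine where it is positive.
\item $\delta\le\max(\eps,\delta_0)$. In particular, $\eps=\delta$ wherever $\eps\ge\delta_0$.
\item Let $f$ be $\delta$ or $\eps$, and let $\xi\in\Sigma$ satisfy $f(\xi)=\delta(\xi)>0$. If $\xi\ne\xi_0$, then $f|_\Sigma$ is convex at $\xi$. If $\xi=\xi_0$, then the sum of $\sigma_v(f)$ over the three rays is at most $1$.
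\end{enumerate}
\end{lemma}

\begin{proof}
Put $P_0=P\cap\cA$, which is normal in $D$, and let $\eta>0$. The depths of the regular module of $D/P$ vanish at $\xi$. So, by (R1), at points close enough to $\xi$ on a given segment the ramification groups of index at least $\eta$ lie in $P$. Such a group is contained in $\cA$ exactly when it lies in $P_0$. Hence, near $\xi$, the function $\eps$ and the largest depth of the regular module of $D/P_0$ agree wherever one of them exceeds $\eta$. This gives (1).

For (2), conjugate so that $P\le R$, and let $s>\max(\eps(\xi),\delta_0)$. Then $D^s\le A$. Choose $s'>0$ with $D^{s'}=P$ and $s-s'>\delta_0$. A homomorphism $\chi:P\to\mathbb Z/p$ defines a cover of the disc of relative radius $e^{-s'}$. This is obtained by extracting a $p$th root of a function $1+h$ with $|h|<1$ and $h(\tau)=0$. On the disc of relative radius $e^{-s}$ we have $|h|<e^{-\delta_0}=|p|^{p/(p-1)}$, so the binomial series for $(1+h)^{1/p}$ converges. Thus $\chi(D^s)=0$. As $A$ is an elementary abelian direct factor of $R$, it follows that $D^s=1$.

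For (3), choose an irreducible $kD$-module $V$ on which $D^{\delta(\xi)}$ acts non-trivially. If $f=\eps$, we can and do choose it so that $P_0$ acts trivially. Since $D^{\delta(\xi)}$ is normal in $D$, it has no non-zero fixed vector, and so every depth of $V$ at $\xi$ equals $\delta(\xi)$. Near $\xi$ we have $m_V\le f\le\delta$. Therefore $\sigma_v(m_V)\ge\sigma_v(f)\ge\sigma_v(\delta)$ for all $v$. If $v$ leaves $\Sigma$, then $\sigma_v(\delta)\ge1$ by (R2). Now (R3) shows that the sum of $\sigma_v(f)-1$ over the directions $v$ in $\Sigma$ is at most $-2$, which is (3).
\end{proof}

\begin{lemma}\label{product}
If $x\in\cA$, $w\in X$ and $w_p\in\cA$, then $(xw)_p\in\cA$.
\end{lemma}

\begin{proof}
Suppose not, so that $x\ne1$. By Riemann's existence theorem we can take for $Y$ a cover with group $\langle x,w\rangle$ whose inertia groups over $1$, $0$ and $\infty$ are generated by conjugates of $x$, $w$ and $xw$. Close to a puncture with inertia generator $g$, the cover is a Kummer cover. There $D^s=\langle g_p\rangle$ for $s\le\delta_0$, and $D^s=1$ for $s>\delta_0$. Thus $\eps=\delta_0$ near $\infty$, $\eps=0$ near $0$ and $1$, and $\delta=\delta_0$ near $1$.

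By Lemma~\ref{depth}, $\eps$ is convex at every point of a ray at which $\eps\ge\delta_0$. So, if $\eps$ is at least $\delta_0$ at some point and is initially non-decreasing in some direction, then it is non-decreasing along the rest of the ray in that direction. Let $\sigma_0,\sigma_1,\sigma_\infty$ be the rates of decrease of $\eps$ at $\xi_0$ along the three rays. Starting from $\infty$, we find that $\eps(\xi_0)\ge\delta_0$ and $\sigma_\infty\ge0$. Since $\eps$ vanishes near $0$ and $1$, we also have $\sigma_0>0$ and $\sigma_1>0$. Lemma~\ref{depth}(3) now gives $\sigma_1<1$.

Let $\xi_1$ be the first point on the ray from $\xi_0$ to $1$ with $\eps(\xi_1)=\delta_0$, and put $r_1=r(\xi_1)$. By convexity, just beyond $\xi_1$ the function $\eps$ decreases at a rate strictly between $0$ and $1$. The function $\delta$ is convex where it is positive, and it equals $\delta_0$ both at $\xi_1$ and near $1$. Hence $\delta=\delta_0$ at all points of the ray beyond $\xi_1$.

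Pull the cover back along $z=1+\zeta^p$. As $x$ has order $p$, we obtain an \'etale cover of the whole open disc $|\zeta|<r_1^{1/p}$. Let $\delta'$ be its depth function. For $d>0$, let $\xi$ be the point of the ray of radius $r_1e^{-d}$, and let $\xi'$ be the point above it. Consider the generic disc at $\xi'$ of relative radius $e^{-s}$. If $s>\delta_0/p$, it maps isomorphically onto a generic disc at $\xi$ of relative radius $|p|e^{-s}<e^{-\delta_0}$. If $s<\delta_0/p$, it is a Galois cover of degree $p$ of the generic disc at $\xi$ of relative radius $e^{-ps}$. The first statement shows that $\delta'(\xi')\le\delta_0/p$ for every $d>0$. Applying (R2) to the new cover improves this to
$$\delta'(\xi')\le(\delta_0-d)/p\qquad\text{for }0<d<\delta_0.$$
Take $d$ small and $(\delta_0-d)/p<s<\delta_0/p$. The cover splits over the disc at $\xi'$ of relative radius $e^{-s}$, so the second statement gives $|D^{ps}|\le p$ at $\xi$. Now $D^{ps}$ contains $D^{\delta_0}$, which is non-trivial because $\delta(\xi)=\delta_0$, and which lies in $\cA$ because $\eps(\xi)<\delta_0$. So $D^{ps}\subseteq\cA$. It follows that $\eps(\xi)\le\delta_0-d$. Thus $\eps$ decreases beyond $\xi_1$ at a rate of at least $1$, a contradiction.
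\end{proof}

\begin{theorem}\label{closed}
Let $X$ be a finite group whose Sylow $p$-subgroup $R$ has exponent $p$. If $A$ is an abelian direct factor of $R$ which is strongly closed in $R$, then $A\in\Syl_p(\langle A^X\rangle)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{product}, the set $\{g\in X\mid g_p\in\cA\}$ is stable under left multiplication by $\cA$. It contains $1$, so it contains $\langle A^X\rangle$. Hence $R\cap\langle A^X\rangle=A$.
\end{proof}

\begin{lemma}\label{test}
Let $X$ be a finite group with an elementary abelian Sylow $p$-subgroup $R$, and let $U\le R$. If $C\le\langle U^X\rangle$ normalizes $R$, then $[R,C]\le\langle U^{N_X(R)}\rangle$.
\end{lemma}

\begin{proof}
By Burnside's fusion theorem, $A=\langle U^{N_X(R)}\rangle$ is strongly closed in $R$. So Theorem~\ref{closed} gives $[R,C]\le R\cap\langle A^X\rangle=A$.
\end{proof}

\section{The Parker--Stroth amalgam}

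We first show how Lemma~\ref{test} disposes of the examples in \cite{PS}. The following observation is also needed in the next section.

\begin{lemma}\label{inv}
Let $q$ be a power of a prime $p\ge5$, and let $V$ be a faithful $\FF_p\Gamma$-module on which no non-trivial $p$-element of the finite group $\Gamma$ acts quadratically. Suppose that $O^{p'}(\Gamma)$ is a $p$-group, $\SL_2(q)$ or $\PSL_2(q)$, and that the involution $t\in\Gamma$ inverts a Sylow $p$-subgroup. Then $t$ normalizes at most two Sylow $p$-subgroups of $\Gamma$, and $N_\Gamma(C_V(t))=C_\Gamma(t)$ is a $p'$-group.
\end{lemma}

\begin{proof}
If $O^{p'}(\Gamma)$ is not a $p$-group, then its Sylow $p$-subgroups form a projective line, on which $t$ acts as a map $x\mapsto b-x$. So $t$ normalizes exactly two of them, and inverts both. In all cases, $C_\Gamma(t)$ is a $p'$-group. If $g$ normalizes $C_V(t)$, then $[g,t]$ centralizes both $C_V(t)$ and $V/C_V(t)$. So $[g,t]$ is a quadratic $p$-element, and $[g,t]=1$.
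\end{proof}

We recall the structure of the fusion system $\cF$ on $S$ constructed in \cite{PS}. There is a group $P_1$ with $S\in\Syl_p(P_1)$ such that $Q=O_p(P_1)$ is extraspecial of order $p^{p-2}$. The quotient $\Gamma=P_1/Q$ acts faithfully on $V=Q/Z(Q)$, and $O^{p'}(\Gamma)\cong\SL_2(p)$ acts as on binary forms of degree $p-4$. There is a self-centralizing subgroup $W$ of order $p^2$ with $W\cap Q=Z(Q)$ and $N_S(W)=WZ_2(S)$. The system $\cF$ is generated by $\cF_S(P_1)$ and $\Aut_\cF(W)\cong\SL_2(p)$. So every morphism whose domain is not $P_1$-conjugate into $W$ is induced by $P_1$.

\begin{proposition}\label{ps}
For $p\ge7$, no finite group of local characteristic $p$ has $\cF$ as its $p$-fusion system.
\end{proposition}

\begin{proof}
Suppose that $G$ is such a group, and put $Z=Z(Q)$. Then $C_G(W)=W$, and so $N_G(W)=W\rtimes L$, where $L\cong\SL_2(p)$ is the centralizer in $N_G(W)$ of an involution $t$. We have $N_S(W)=WU$ with $U\in\Syl_p(L)$. Let $C=\{c_\lambda\mid\lambda\in\FF_p^\times\}$ be a complement to $U$ in $N_L(U)$, where $c_\lambda$ acts on $Z$, $W/Z$ and $U$ as $\lambda$, $\lambda^{-1}$ and $\lambda^2$. Thus $t=c_{-1}$. All $\cF$-automorphisms of $WU$ are induced by $N_{P_1}(S)$, and $C_G(WU)=Z$. Therefore $C$ normalizes $S$ and $Q$, and $Z_2(S)=UZ$.

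The module $V$ is uniserial for $S/Q\cong W/Z$. So $c_\lambda$ acts on its composition factors, from the bottom upwards, as $\lambda^2,\lambda^3,\dots,\lambda^{p-2}$. Hence $R=C_S(t)$ is a subgroup of $Q$ of order $p^{(p-3)/2}\ge p^2$ with $R\cap Z=1$. In particular, $R$ is elementary abelian and $N_Q(R)=C_Q(R)=RZ$.

Lemma~\ref{inv} applies to $V$. The two Sylow $p$-subgroups of $\Gamma$ normalized by $t$ have fixed lines on $V$ which are respectively centralized and inverted by $t$, so $C_\Gamma(t)$ does not interchange them. It follows that $N_{P_1}(R)$ normalizes $S$ and has Sylow $p$-subgroup $RZ$. Every morphism of $\cF$ defined on $R$ is induced by $P_1$. So $RZ\in\Syl_p(N_G(R))$, and $N_G(R)$ normalizes $R\cap Z_2(S)=U$. As $N_G(R)$ has characteristic $p$, its abelian Sylow subgroup $RZ$ is normal. Since $t$ inverts $Z$, we conclude that $R\in\Syl_p(C_G(t))$.

Now $C\le L=\langle U^L\rangle\le C_G(t)$, and Lemma~\ref{test} gives $[R,C]\le U$. But $c_\lambda$ acts on a composition factor of $R/U$ as $\lambda^4$, and $p-1$ does not divide $4$.
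\end{proof}

\section{The pearls}

The \emph{sectional rank} of a $p$-group is the largest rank of an elementary abelian section. For the rest of the paper we work under the following assumption.

\begin{hypothesis}\label{hyp}
$G$ is a finite group of local characteristic $p$, and $S\in\Syl_p(G)$ has sectional rank at most $r$ and class at least $6$. The prime $p$ is large, by which we mean that it exceeds finitely many bounds depending only on $r$.
\end{hypothesis}

The theorem of Larsen and Pink \cite[Theorem 0.2]{LP} says that a finite subgroup $\Gamma$ of $\GL_r$ over a field of characteristic $p$ has normal subgroups $\Gamma_3\le\Gamma_2\le\Gamma_1$ with the following properties. The index $|\Gamma:\Gamma_1|$ is bounded in terms of $r$, the quotient $\Gamma_1/\Gamma_2$ is a direct product of simple groups of Lie type in characteristic $p$, the quotient $\Gamma_2/\Gamma_3$ is an abelian $p'$-group, and $\Gamma_3$ is a $p$-group.

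\begin{lemma}\label{lie}
If $Y$ lies in a $p$-local subgroup of $G$, then $O^{p'}(Y)/O_p(Y)$ is a (possibly empty) central product of quasisimple groups of Lie type in characteristic $p$.
\end{lemma}

\begin{proof}
Let $Y\le N$ with $N$ a $p$-local subgroup. Then $\Gamma=Y/O_p(Y)$ acts faithfully on the sum of the $Y$-composition factors of $O_p(N)/\Phi(O_p(N))$. So $\Gamma\le\GL_r(p)$ and $\Gamma_3=1$. As $p$ is large, $O^{p'}(\Gamma)\le\Gamma_1$. The group $\Gamma_2$ has at most $r<p$ eigenspaces, so every $p$-element of $\Gamma$ centralizes it. Thus $O^{p'}(\Gamma)$ is a central extension of $\Gamma_1/\Gamma_2$ by a $p'$-group. It is generated by $p$-elements, so it is perfect.
\end{proof}

Set
$$M=\langle N_G(D)\mid 1\ne D\trianglelefteq S\rangle.$$
Our aim in this section is to show that $N_G(D)\le M$ whenever $1\ne D\le S$. Until the end of the section we suppose that this is false.

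Among the $p$-local subgroups $N\not\le M$, choose one with $|N\cap M|_p$ maximal. We may assume that $T=N\cap S$ is a Sylow $p$-subgroup of $N\cap M$. Then $1\ne T\ne S$. As $N_S(T)>T$, the normalizer of every non-trivial characteristic subgroup of $T$ lies in $M$. In particular $N_G(T)\le M$, and the choice of $N$ gives
\begin{equation}\label{max}
\text{if }1\ne D\trianglelefteq T\text{ and }N_G(D)\not\le M,\text{ then }T\in\Syl_p(N_G(D)).
\end{equation}
Likewise $T\in\Syl_p(N)$.

Let $C(N,T)$ be generated by the normalizers in $N$ of the non-trivial characteristic subgroups of $T$. For $p\ge5$, the local $C(G,T)$-theorem \cite{BHS} states that $N=C(N,T)E_1\cdots E_l$, where the subgroups $E_i$ commute pairwise and are permuted by $N$. Each $E_i$ is perfect with $E_i/O_p(E_i)\cong\SL_2(q_i)$ for some power $q_i$ of $p$. Moreover $O_p(E_i)=[O_p(E_i),E_i]$ is elementary abelian and, modulo its fixed points, it is a natural module.

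Since $C(N,T)\le M$, some $E=E_i$ is not contained in $M$. Write $q=q_i=p^a$ and $W=O_p(E)$, and note that $a\le r$. The action of the central involution of $E/W$ shows that $W$ is the natural module and that $E=W\rtimes L$, where $L\cong\SL_2(q)$. As $l\le r<p$, the group $T$ normalizes $E$. As $\Aut(E)=W\rtimes\Gamma\mathrm L_2(q)$ and $a<p$, it induces inner automorphisms on $E$. Hence
$$T=T_1\times X,\qquad T_1=T\cap E=WU,\qquad X=C_T(E),$$
where $U\in\Syl_p(L)$. Put $Z=Z(T_1)=T_1'$. Let $C=\{c_\lambda\mid\lambda\in\FF_q^\times\}$ be a complement to $U$ in $N_L(U)$, and let $t=c_{-1}$ be the central involution of $L$.

We write $F(j)$ for the $\FF_pC$-module $\FF_q$ on which $c_\lambda$ acts as $\lambda^j$. The notation can be chosen so that $Z\cong F(1)$, $W/Z\cong F(-1)$ and $U\cong F(2)$. Since $p$ is large, a congruence $\sum_{i<a}b_ip^i\equiv0\pmod{q-1}$ with the $|b_i|$ bounded in terms of $r$ forces every $b_i$ to vanish. This has two consequences for non-zero integers $i,j,m$ of absolute value at most $r+3$. First, the modules $F(j)$ are irreducible, non-trivial and pairwise non-isomorphic. Secondly,
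\begin{equation}\label{weights}
\begin{minipage}{0.8\textwidth}
a non-zero $C$-equivariant biadditive map $F(i)\times F(j)\to F(m)$ exists only if $m=i+j$, and then it is a scalar multiple of the field multiplication.
\end{minipage}
\end{equation}

\begin{lemma}\label{step}
Let $P$ be a $C$-invariant $p$-subgroup of $G$ which is not a Sylow $p$-subgroup. Suppose that $P_0$ is characteristic in $P$, and that $P/P_0=\Lambda_1\oplus\Lambda_2$ with $\Lambda_1\cong F(-1)$ and $\Lambda_2\cong F(j)$, where $2\le j\le r$. Assume that $\Aut(P)$ acts $\FF_q$-semilinearly on $P/P_0$, and that $P$ is a Sylow $p$-subgroup of the normalizer of the preimage of $\Lambda_1$. Then $N_G(P)$ has a normal Sylow $p$-subgroup $P^+$. Furthermore, $P^+/P\cong F(j+1)$ acts on $P/P_0$ as the group of all transvections with axis $\Lambda_2$.
\end{lemma}

\begin{proof}
Let $P^+=O^{p'}(N_G(P))$. It induces a subgroup $\Gamma$ of $\SL_2(q)$ on $P/P_0$. A $p$-element of $P^+$ that fixes $\Lambda_1$ lies in $P$. So $\Gamma\ne1$, and no non-trivial $p$-element of $\Gamma$ fixes $\Lambda_1$.

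If $\Gamma$ is not a $p$-group, then Dickson's theorem shows that it is conjugate to $\SL_2(q_0)$ for a proper subfield $\FF_{q_0}$. Its non-trivial $p$-elements then fix a $C$-invariant set of $q_0+1\le\sqrt q+1$ lines. But the orbits of $C$ on the lines other than $\Lambda_1$ and $\Lambda_2$ have length at least $(q-1)/(j+1)>\sqrt q+1$. So $\Gamma$ is a $p$-group. Its fixed line is $C$-invariant, and is therefore $\Lambda_2$. The transvections with this axis form the irreducible module $F(j+1)$, so $\Gamma$ contains them all.

Finally, $P$ is a normal Sylow $p$-subgroup of the kernel of $P^+\to\Gamma$. So $P^+$ is $p$-soluble, and it is a $p$-group by Lemma~\ref{lie}.
\end{proof}

Notice that the semilinearity condition holds if the commutator map from $P/P_0\times P/P_0$ to $P'/[P',P]$ is the determinant $\FF_q^2\times\FF_q^2\to\FF_q$. Indeed, automorphisms then permute the $\FF_q$-lines, as these are the maximal isotropic subgroups.

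\begin{lemma}\label{pearl}
$X=1$, and $T_1\in\Syl_p(N_G(W))$.
\end{lemma}

\begin{proof}
Let $s\in N_S(T)\setminus T$. Write $X$ as a direct product of indecomposable groups $X_i$, and note that $T_1$ is also indecomposable. By the Krull--Remak--Schmidt theorem, $s$ permutes the non-abelian groups among $T_1Z(T)$ and the $X_iZ(T)$. There are at most $r<p$ of them, so $s$ fixes each. Hence $s$ normalizes $X'$. As $E$ centralizes $X'$, statement \eqref{max} gives $X'=1$.

Now $Z(T)=Z\times X$ and $T\in\Syl_p(N_G(WX))$, again by \eqref{max}. So Lemma~\ref{step} applies with $P=T$ and $P_0=Z(T)$, and yields $T^+$ with $T^+/T\cong F(3)$. The group $T^+$ acts on $T/Z(T)$ with determinant $1$, so it centralizes $Z=T'$. Since $C$ centralizes $Z(T)/Z$, so does $T^+=[T^+,C]T$. Commutation therefore gives a $C$-homomorphism from $T^+/T$ to $\Hom(Z(T)/Z,Z)$. The latter is a sum of copies of $F(1)$, so this map is zero. Thus $T^+$ centralizes $X$, and \eqref{max} shows that $X=1$.
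\end{proof}

The next lemma describes the normalizer tower of $W$. For $q=p$ compare \cite{Gr}. The groups concerned have order bounded by $p^{r(r+2)}$ and $p$ is large, so we identify them with Lie rings by the Lazard correspondence.

\begin{lemma}\label{tower}
There is a $C$-invariant Sylow $p$-subgroup $S^*$ of $G$ of the form
$$S^*=V_{-1}\oplus V_1\oplus V_2\oplus\dots\oplus V_n,$$
where $V_j\cong F(j)$, $V_2=U$ and $n\ge6$. The only non-zero brackets are $[V_j,V_{-1}]=V_{j-1}$ for $2\le j\le n$, and they are given by scalar multiples of the field multiplication.
\end{lemma}

\begin{proof}
Put $T_0=W$. Suppose inductively that $T_i$ is a $C$-invariant group with the stated structure for $n=i+1$, that $T_{i-1}$ is obtained from it by omitting $V_{i+1}$, and that $T_i\in\Syl_p(N_G(T_{i-1}))$. This holds for $i=1$ by Lemma~\ref{pearl}. Since $V_1\oplus\dots\oplus V_{i+1}$ is elementary abelian, $i+1\le r$.

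If $T_i$ is not a Sylow $p$-subgroup of $G$, apply Lemma~\ref{step} with $P=T_i$ and $P_0=T_i'$, and put $T_{i+1}=P^+$. The $C$-composition factors of $T_{i+1}$ are pairwise non-isomorphic, so $T_{i+1}=T_i\oplus V_{i+2}$ with $V_{i+2}\cong F(i+2)$. By \eqref{weights}, $[V_{i+2},V_j]=0$ for $j\ge1$ and $[V_{i+2},V_{-1}]\le V_{i+1}$. The last bracket is non-zero, because $V_{i+2}$ acts non-trivially on $T_i/T_i'$. This completes the induction.

The process stops at a Sylow $p$-subgroup $S^*$. Its class is $n$, so $n\ge6$.
\end{proof}

\begin{proposition}\label{push}
Under Hypothesis~\ref{hyp}, $N_G(D)\le M$ for every non-trivial $p$-subgroup $D$ of $M$.
\end{proposition}

\begin{proof}
We may assume that $D\le S$, and continue with the notation above. Let $A=V_1\oplus\dots\oplus V_n$. An element of $S^*\setminus A$ has centralizer $V_1$ in $A$, and does not act quadratically on $A$. So $A$ is the only abelian subgroup of its order in $S^*$, and every $p$-subgroup of $G$ containing $A$ normalizes $A$. As $N_G(A)$ has characteristic $p$, the group $\Gamma=N_G(A)/A$ acts faithfully on $A$.

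The Sylow $p$-subgroup $S^*/A\cong F(-1)$ of $\Gamma$ is abelian, and the $r!$-th powers in $C$ act irreducibly on it. So, by Lemma~\ref{lie}, $O^{p'}(\Gamma)$ is $S^*/A$, $\SL_2(q)$ or $\PSL_2(q)$. The involution $t$ inverts $S^*/A$, so Lemma~\ref{inv} applies. Put
$$R=C_A(t)=V_2\oplus V_4\oplus V_6\oplus\cdots.$$
Then $N_\Gamma(R)$ is a $p'$-group, and so $A\in\Syl_p(N_G(R))$. As $N_G(R)$ has characteristic $p$, the abelian group $A$ is normal in it. Consequently $R\in\Syl_p(C_G(t))$. By Lemma~\ref{inv} again, $N_G(R)$ has a subgroup of index at most $2$ that normalizes $S^*$, and hence normalizes $R\cap Z_2(S^*)=U$.

Since $C\le L=\langle U^L\rangle\le C_G(t)$, Lemma~\ref{test} now gives $|[R,C]|\le q^2$. However $[R,C]=R$ has order at least $q^3$. This is the desired contradiction.
\end{proof}

\section{The parabolic subgroups}

Let $\cP$ be the set of subgroups $P$ of $G$ such that $S\le P=O^{p'}(P)$, $O_p(P)\ne1$, and $P/O_p(P)$ is one of $\SL_2(q)$, $\PSL_2(q)$, $\SU_3(q)$ and $\PSU_3(q)$ for some power $q$ of $p$. Set $H=\langle S,P\mid P\in\cP\rangle$. If $1\ne D\trianglelefteq S$, then Lemma~\ref{lie} shows that $O^{p'}(N_G(D))$ is generated by $S$ and members of $\cP$. So, by the Frattini argument,
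$$M=HN_G(S),\qquad H\trianglelefteq M.$$
For $P\in\cP$ we have $N_P(S)=ST_P$, where $T_P$ is a cyclic $p'$-group. Put $B=\langle S,T_P\mid P\in\cP\rangle$.

\begin{lemma}\label{borel}
$B/S$ is abelian.
\end{lemma}

\begin{proof}
The $p'$-group $N_G(S)/S$ acts faithfully on $V=S/\Phi(S)$. By Jordan's theorem, which is contained in that of Larsen and Pink, there is an integer $J$ depending only on $r$ such that the $J$th powers in $N_G(S)/S$ commute.

The group $T_P$ is a quotient of $\FF_q^\times$ or of $\FF_{q^2}^\times$. Its eigenvalues on $V$ occur on $S/O_p(P)$ or on irreducible $P/O_p(P)$-modules of dimension at most $r$. By Steinberg's tensor product theorem, they are characters $\lambda\mapsto\lambda^{\sum b_ip^i}$ with the $|b_i|$ bounded in terms of $r$. As $p$ is large, distinct characters of this form have distinct $J$th powers. So $T_P$ and its subgroup of $J$th powers have the same eigenspaces, and hence the same centralizer in $\GL(V)$. It follows that the groups $T_P$ commute with each other modulo $S$.
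\end{proof}

\begin{lemma}\label{pairs}
$B$ normalizes every member of $\cP$. If $P$ and $P'$ are distinct members of $\cP$ and $Y=\langle P,P'\rangle$, then $O_p(Y)\ne1$, and $Y/O_p(Y)$ is a group of Lie type of rank $2$ in characteristic $p$ or a central product of two such groups of rank $1$. The subgroups $P$ and $P'$ correspond to its two minimal parabolic subgroups.
\end{lemma}

\begin{proof}
Suppose first that $P\ne P'$ are both normalized by $B_0=N_P(S)N_{P'}(S)$. If $O_p(Y)=1$, then $PB_0$ and $P'B_0$ form a weak $BN$-pair of rank $2$. For $p\ge5$, the main theorem of \cite{DS} says that such a pair is locally isomorphic to the pair of maximal parabolic subgroups in an automorphism group of $\PSL_3$, $\mathrm{PSp}_4$, $\PSU_4$, $\PSU_5$, $\mathrm G_2$ or ${}^3\mathrm D_4$ over a field of characteristic $p$. There are no field automorphisms of order $p$, as $p$ is large. So $S$ has class at most $5$, contrary to Hypothesis~\ref{hyp}.

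Thus $O_p(Y)\ne1$, and Lemma~\ref{lie} applies to $Y$. By Tits' lemma \cite[Theorem 2.6.7]{GLS}, $P$ and $P'$ are the groups $O^{p'}$ of minimal parabolic subgroups of $Y$. So $Y$ has the stated form. Moreover $N_P(S)\ne N_{P'}(S)$, because $N_Y(S)/S=B_0/S$ is not cyclic.

Now let $P\in\cP$ and $b\in B$. By Lemma~\ref{borel}, $N_{P^b}(S)=N_P(S)$, so the preceding paragraph forces $P^b=P$. Hence $B$ normalizes each member of $\cP$, and the argument above applies to every pair.
\end{proof}

Write $\cP=\{P_i\mid i\in I\}$, and let $T$ now denote a complement to $S$ in $B$. The next lemma is an instance of a theorem of Niles \cite{Ni}. We include the proof.

\begin{lemma}\label{bn}
$HB$ has a $BN$-pair with Borel subgroup $B$ and minimal parabolic subgroups $P_iB$.
\end{lemma}

\begin{proof}
As $T$ is abelian, it normalizes the torus $T\cap P_i$ of $P_i$. So a Weyl element of $P_i/O_p(P_i)$ normalizes the image of $T$. By the Frattini argument it has a representative $n_i\in N_{P_i}(T)$. Put $N_0=N_B(T)=T\times C_S(T)$. Since $C_S(T)\le O_p(P_i)$, the element $n_i$ normalizes $N_0$. Let $N=\langle N_0,n_i\mid i\in I\rangle$. Then $N$ normalizes $T$, and so $B\cap N=N_0$.

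For $i\ne j$, let $2m_{ij}$ be the order of the Weyl group of $Y_{ij}/O_p(Y_{ij})$, where $Y_{ij}=\langle P_i,P_j\rangle$. The elements $n_i$ and $n_j$ represent its fundamental reflections, so $n_i^2$ and $(n_in_j)^{m_{ij}}$ lie in $N_0$. Thus $N/N_0$ is a quotient of the Coxeter group $\cW=\langle s_i\mid i\in I\rangle$ with matrix $(m_{ij})$. For $w\in\cW$ the subgroup $S_w=S\cap w^{-1}Sw$ is well defined and $T$-invariant. We claim that
\begin{equation}\label{cover}
\ell(ws_i)>\ell(w)\quad\text{implies}\quad S=S_wO_p(P_i).
\end{equation}
This is clear for $w=1$, and we use induction on $\ell(w)$. Choose $j$ with $\ell(ws_j)<\ell(w)$. Write $w=w'v$, where $v\in\langle s_i,s_j\rangle$ and $w'$ is the shortest element of $w\langle s_i,s_j\rangle$. By induction, $S_{w'}$ covers both $S/O_p(P_i)$ and $S/O_p(P_j)$. The Frattini quotients of these two groups are non-isomorphic irreducible $T$-modules, and their sum is the Frattini quotient of $S/O_p(Y_{ij})$. So $S=S_{w'}O_p(Y_{ij})$. It follows that $S_wO_p(Y_{ij})\ge S_v$. Since $\ell(vs_i)>\ell(v)$, we have $S=S_vO_p(P_i)$ in the rank $2$ group $Y_{ij}$. This proves \eqref{cover}.

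If $\ell(ws_i)>\ell(w)$, then \eqref{cover} gives $wBs_i\subseteq Bws_iB$. Otherwise we apply this to $ws_i$ and use $P_iB=B\cup Bs_iB$, obtaining $wBs_i\subseteq BwB\cup Bws_iB$. The remaining axioms are immediate.
\end{proof}

\begin{proposition}\label{parabolic}
Either $M$ is a $p$-local subgroup of $G$, or $H$ is a simple group of Lie type in characteristic $p$ of rank at least $3$ and $H\le M\le\Aut(H)$.
\end{proposition}

\begin{proof}
If $O_p(H)\ne1$, then $M=N_G(O_p(H))$. So assume that $O_p(H)=1$. Then $|I|\ge3$ by Lemma~\ref{pairs}. A normal subgroup of $HB$ contained in $B$ is a $p'$-group that centralizes $S$, and so it is trivial.

Suppose that $I$ is the disjoint union of non-empty sets $I_1$ and $I_2$ with $m_{ij}=2$ for all $i\in I_1$ and $j\in I_2$. For such $i$ and $j$, both $O^p(P_i)$ and $O^p(P_j)$ are normal in $Y_{ij}$. So the two subgroups $K_h=\langle O^p(P_i)\mid i\in I_h\rangle$ are normal in $HB$. By Lemma~\ref{bn} their intersection lies in $B$, so it is trivial and $[K_1,K_2]=1$. The $p$-local subgroup $N=N_G(S\cap K_1)$ contains $S$ and $K_2$, and
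$$[O_p(N),K_2]\le O_p(N)\cap K_2\le O_p(H)=1.$$
This is impossible, as $N$ has characteristic $p$.

So $HB$ acts faithfully and chamber-transitively on a finite thick irreducible building of rank at least $3$. By \cite{Ti}, this is the building of a finite simple group $H_0$ of Lie type, and its panels show that the characteristic is $p$. By \cite{Se}, a chamber-transitive group of automorphisms of such a building contains $H_0$ when $p\ge5$. As $p$ is large, it does not divide $|\mathrm{Out}(H_0)|$. Hence $S\le H_0$ and $H=H_0$. Finally $C_M(H)\le C_G(S)\le S\le H$, so $C_M(H)=1$.
\end{proof}

\section{The identification}

Suppose now that $H$ is simple of Lie type, as in Proposition~\ref{parabolic}. As $p$ is large, $S$ has exponent $p$. As $S$ has class at least $6$, the untwisted root system $\Phi$ of $H$ appears in the first row of the following table. The second row gives the subsystem orthogonal to the highest root $\alpha$.
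$$\begin{array}{c|cccccccc}
\Phi&A_n\,(n\ge6)&B_n\,(n\ge4)&C_n\,(n\ge4)&D_n\,(n\ge5)&F_4&E_6&E_7&E_8\\\hline
\alpha^\perp&A_{n-2}&A_1B_{n-2}&C_{n-1}&A_1D_{n-2}&C_3&A_5&D_6&E_7
\end{array}$$
Let $K\cong\SL_2(q)$ be generated by the root subgroups for $\pm\alpha$, and let $t$ be its central involution. Then $O^{p'}(C_H(t))$ is the central product of $K$ and the groups belonging to the components of $\alpha^\perp$ (see \cite[Section 4.5]{GLS}). Exactly one factor $K_0$ is not of type $A_1$. Let $R_0\in\Syl_p(K_0)$, and let $A$ be a Sylow $p$-subgroup of the product of the other factors. Then $A$ is abelian, $R_0\ne1$, and both are strongly closed in $R=A\times R_0\in\Syl_p(C_M(t))$ with respect to $C_M(t)$.

\begin{lemma}\label{classical}
$C_G(t)\le M$.
\end{lemma}

\begin{proof}
Put $X=C_G(t)$. By Proposition~\ref{push} and Alperin's fusion theorem, $R\in\Syl_p(X)$ and $C_M(t)$ controls $X$-fusion in $R$. So $A$ and $R_0$ are strongly closed with respect to $X$. By Theorem~\ref{closed}, $A$ is a Sylow $p$-subgroup of $X_1=\langle A^X\rangle$.

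Choose $1\ne z\in R_0$ and put $X_2=X_1\langle z\rangle$. Then $A\times\langle z\rangle\in\Syl_p(X_2)$, and $\langle z\rangle$ is strongly closed in this group. By Theorem~\ref{closed} again, $\langle z\rangle$ is a Sylow $p$-subgroup of $X_3=\langle z^{X_2}\rangle$. So $Y=X_1\cap X_3$ is a normal $p'$-subgroup of $X_2$ with $X_3=Y\langle z\rangle$, and $X_2=YN_{X_2}(\langle z\rangle)$. As $A\times\langle z\rangle$ is abelian and not cyclic, $Y$ is generated by the centralizers in $Y$ of its non-trivial elements. Now Proposition~\ref{push} gives $X_1\le X_2\le M$, and then $X=X_1N_X(A)\le M$.
\end{proof}

We need one case of Aschbacher's classical involution theorem \cite[Corollary III]{As}: if $F^*(G)$ is simple, and an involution $t$ of $G$ lies in a component of $C_G(t)$ isomorphic to $\SL_2(q)$ with $q$ odd, then $F^*(G)$ is a group of Lie type in odd characteristic or $\mathrm M_{11}$. Everything is now in place for the main result.

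\begin{theorem}\label{main}
For every positive integer $r$ there is a number $p_0(r)$ with the following property. Let $p\ge p_0(r)$ be a prime, and let $G$ be a finite group of local characteristic $p$ whose Sylow $p$-subgroups have sectional rank at most $r$ and class at least $6$. Then one of the following holds:
\begin{enumerate}
\item $F^*(G)$ is a simple group of Lie type in characteristic $p$;
\item $O_p(G)\ne1$; or
\item $G$ has a strongly $p$-embedded $p$-local subgroup.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $p_0(r)$ so that Hypothesis~\ref{hyp} holds. By Proposition~\ref{push}, either $M=G$ or $M$ is strongly $p$-embedded in $G$. If $M$ is $p$-local, then (2) or (3) holds. So, by Proposition~\ref{parabolic}, we may assume that $H$ is simple of Lie type in characteristic $p$. Then $O_p(G)=1$. Also $O_{p'}(G)=1$, since $S$ has a non-cyclic abelian subgroup and $G$ has local characteristic $p$.

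Every minimal normal subgroup $N$ of $G$ therefore meets $S$ non-trivially, and so contains $H$. Thus $N$ is unique, and $N=F^*(G)$. If $N$ were not simple, each of its simple factors would centralize a non-trivial subgroup of $S$. This would give $N\le M$ and then $N=H$, which is absurd. So $N$ is simple.

By Lemma~\ref{classical}, $K$ is a component of $C_G(t)$. Since $p$ is large, the classical involution theorem shows that $N$ is of Lie type in some odd characteristic $\ell$. The components of $C_N(t)$ are then of Lie type in characteristic $\ell$. One of them is $K\cong\SL_2(q)$, where $q$ is a power of the large prime $p$. Hence $\ell=p$.
\end{proof}

We end by recording what has not been proved. We have not computed $p_0(r)$, and we do not treat Sylow subgroups of class at most $5$ or exclude case (3) of Theorem~\ref{main}. Also, Proposition~\ref{ps} is not a classification-free proof that the systems of \cite{PS} are exotic. In an arbitrary finite group, $O_{p'}(C_G(W))$ might have even order, and then there need be no involution that plays the part of $t$.

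\end{document}
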